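\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Subvarieties of minimal class]{Subvarieties of minimal class on a general polarized abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the subvarieties of minimal cohomology class on a general abelian variety with a polarization of arbitrary type. We bound the dimension of their families in every codimension. This extends the non-existence theorems of Matsusaka and Debarre to many non-principal polarizations, of arbitrarily large degree. In codimension two the bound is attained in every dimension. For curves on abelian fourfolds, we decide whether the minimal class is effective for all polarizations of prime power degree.
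\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $(X,L)$ be a complex abelian variety of dimension $n$ with a polarization of type $\delta=(\delta_1,\dots,\delta_n)$, where $\delta_i\mid\delta_{i+1}$. For $1\le c\le n-1$ the class
\[
\gamma_c=\gamma_c(X):=\frac{c_1(L)^c}{c!\,\delta_1\cdots\delta_c}\in H^{2c}(X,\Z)
\]
is integral and indivisible. It is called the \emph{minimal class} of codimension $c$, and it generates the group of integral Hodge classes of degree $2c$ when $(X,L)$ is very general. The problem considered here is whether $\gamma_c$ is the class of a subvariety for general $(X,L)$ and, if so, how large the family of these subvarieties can be.

For principal polarizations the answer is known. By Matsusaka's criterion \cite{matsusaka}, a curve of minimal class exists only on Jacobians, hence not on a general $X$ of dimension $n\ge4$. Subvarieties of higher dimension were studied by Ran \cite{ran}, and Debarre \cite{debarre-min} proved that for $n\ge 4$ none of $\gamma_2,\dots,\gamma_{n-1}$ is effective on a general $X$. More recently Engel, de Gaay Fortman and Schreieder \cite{egfs} showed that, on a very general principally polarized abelian variety of dimension $n\ge4$, the class of any curve is an even multiple of $\gamma_{n-1}$. By an isogeny of odd degree, their theorem also excludes curves of minimal class when $n\ge4$ and $\delta_n$ is odd.

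For other types the situation is different. Curves of minimal class exist on all abelian surfaces and threefolds. Those of genus $n$ were counted by Lange and Sernesi \cite{ls}, and virtual counts in all genera are studied in \cite{bopy}. The Prym construction of Bardelli, Ciliberto and Verra \cite{bcv} and of Nagaraj and Ramanan \cite{nr} gives a curve of minimal class on the general fourfold of type $(1,1,1,2)$. In the opposite direction there are lower bounds for the genus \cite{pirola,bcv} and for the degree \cite{debarre-deg,alvarado} of a curve on a very general abelian variety. These concern the size of the curve, whereas in fixed dimension the degree $n\delta_n$ of $\gamma_{n-1}$ can be arbitrarily large compared with $(L^n)^{1/n}$.

In this paper we give an obstruction which applies in every codimension and does not involve the first $c-1$ entries of the type. It is expressed in terms of the integer
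\begin{equation}\label{chi}
\chi_c(\delta):=\frac{\delta_{c+1}}{\delta_c}\cdot\frac{\delta_{c+2}}{\delta_c}\cdots\frac{\delta_n}{\delta_c}.
\end{equation}
Neither $\gamma_c$ nor $\chi_c$ changes when $L$ is replaced by a multiple, so we may assume $\delta_1=1$. Our results are collected in the following statement.

\begin{teo}\label{main}
Let $(X,L)$ be a general polarized abelian variety of type $\delta$, with $\delta_1=1$, and let $2\le c\le n-1$.
\begin{enumerate}
\item[a)] Up to translation, the effective cycles of class $\gamma_c$ form a family of dimension at most
\[
\chi_c(\delta)-1-\frac{(c-2)(2n-c-3)}{2}.
\]
If this number is negative, then $\gamma_c$ is not effective.
\item[b)] If $\delta_3$ is even, then $\gamma_2$ is effective. If $\delta_2$ is even, then the bound in a) is an equality for $c=2$.
\item[c)] Assume $\delta_c=\delta_n$. Then $\gamma_c$ is effective if and only if $c=2$ and either $n=3$ or $\delta_2$ is even.
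\item[d)] Put $e=\delta_n/\delta_{n-1}$. If the minimal curve class is effective, then $e\ge 1+\binom{n-2}{2}$. If $n=4$ and $e$ is even, then it is effective.
\end{enumerate}
\end{teo}

The proofs are given in Theorems \ref{teo2}, \ref{teo3} and \ref{teocurves}. For $\delta=(1,\dots,1)$, part c) recovers the results on the general $X$ recalled above. Together with \cite{egfs}, part d) decides the existence of curves of minimal class when $n=4$ and $\delta_4$ is a prime power, and in every dimension when $\delta_n$ is prime (Corollary \ref{corcurves}).

We do not solve the problem for all types, since a) leaves existence open when $\chi_c$ is large. For curves on fourfolds, Theorem \ref{main} says nothing about existence when $e$ is odd and greater than $1$.

We argue by induction on the codimension, letting $X$ degenerate to a $\C^*$-extension of an abelian variety $A$ of dimension $n-1$. Degenerations of this kind were used in \cite{bcv} to study the genus of curves. Here we keep track of the class instead. The limit of a subvariety of minimal class projects to a subvariety $D\subset A$ which is again of minimal class. The main points are that $D$ determines the limit up to the action of $\C^*$ and countably many choices, and that $D$ must meet a general translate of itself along a divisor.

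Section 1 contains the preliminaries on minimal classes and on the degeneration. The limit cycles are described in section 2. Sections 3 and 4 deal with the cases $c=2$ and $c\ge3$. In section 5 we specialize to curves and use Prym varieties to obtain further cases of equality.

\section{Preliminaries}

\subsection{Minimal classes}\label{minimal}
Subvarieties are reduced and irreducible, and the empty set has dimension $-\infty$. We write $Z+x$ for the translate of a cycle $Z$ by a point $x$. Throughout the paper $k=n-c$.

Let $a_1,b_1,\dots,a_n,b_n$ be a symplectic basis of $H_1(X,\Z)$ for $L$. With the orientations given by $L$, the Poincar\'e dual of $\gamma_c$ is
\begin{equation}\label{dual}
\sum_{|J|=k}\ \frac{\prod_{i\notin J}\delta_i}{\delta_1\cdots\delta_c}\ \bigwedge_{j\in J}(a_j\wedge b_j).
\end{equation}

Denote by $\cC_c(X)$ the Chow variety of effective cycles of class $\gamma_c$. These varieties are the fibres of a proper morphism onto a closed subset of an irreducible moduli space of polarized abelian varieties with level structure. Hence $\dim\cC_c(X)$ takes its minimum on a dense Zariski open subset of the moduli space. We put
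\[
N_c(\delta):=\min_{(X,L)}\dim\cC_c(X)-n .
\]

If $(X,L)$ is very general, every Hodge class is a rational multiple of a power of $c_1(L)$ (Mattuck's theorem, \cite[Theorem 17.4.1]{bl}). We will use the following consequences.
\begin{itemize}
\item[-] The class of a subvariety of codimension $c$ is a positive integral multiple of $\gamma_c$. In particular every element of $\cC_c(X)$ is a subvariety.
\item[-] $X$ is simple, so every proper subvariety has finite stabilizer.
\item[-] If $Y\to X$ is a non-constant morphism from a projective variety, then $\Pic^0(X)\to\Pic(Y)$ has finite kernel. Indeed the Albanese variety of a resolution of $Y$ surjects onto $X$.
\end{itemize}
Thus $N_c(\delta)=-\infty$ if $\gamma_c$ is not effective on the general $X$. Otherwise $N_c(\delta)\ge0$, and it is the dimension of the family up to translation.

For $c=1$, the line bundles of class $\gamma_1$ have $\chi_1(\delta)$ independent sections. Therefore
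\begin{equation}\label{divisors}
N_1(\delta)=\chi_1(\delta)-1 .
\end{equation}

\subsection{Isogenies}
In the next lemma we do not assume that the first entry of a type is $1$.

\begin{lemma}\label{isogeny}
Let $\delta,\delta'$ be types with $\delta_i\mid\delta'_i$ for $i\le c$ and $\delta_i=\delta'_i$ for $i>c$. For every $X$ of type $\delta$ there is an isogeny $\pi:X'\to X$, with $X'$ of type $\delta'$, such that $\pi_*\gamma_c(X')=\gamma_c(X)$. In particular $N_c(\delta)\ge N_c(\delta')$.
\end{lemma}
\begin{proof}
Take the sublattice generated by the vectors $(\delta'_i/\delta_i)a_i$ and $b_i$. Then $\pi^*L$ has type $\delta'$ and $\deg\pi=\prod_{i\le c}\delta'_i/\delta_i$. This gives the formula for $\pi_*\gamma_c(X')$. The map $\pi_*:\cC_c(X')\to\cC_c(X)$ has finite fibres because $\pi$ is finite.
\end{proof}

\subsection{The rank one degeneration}\label{degeneration}
We recall Mumford's construction in the form that we need (see \cite[\S1]{mumford} and \cite[Chapter III]{fc}). Assume $\delta_1=1$ and put $\bar\delta=(\delta_2,\dots,\delta_n)$. Fix $\tau$ in the Siegel space of degree $n-1$ and $\zeta\in\C^{n-1}$. Let $a_i$ be the columns of $\operatorname{diag}(\delta)$ and let $b_i$ be the columns of
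\[
\begin{pmatrix}s&\zeta^T\\ \zeta&\tau\end{pmatrix},\qquad \operatorname{Im}s\gg0 .
\]
The quotient of $\C^n$ by the lattice they generate is a polarized abelian variety $X_t$ of type $\delta$, which depends only on $t=e^{2\pi i s}$.

The projection $\C^n\to\C^{n-1}$ which forgets the first coordinate kills $a_1$. It sends $a_2,b_2,\dots,a_n,b_n$ to a symplectic basis for a polarized abelian variety $(A,L_A)$ of type $\bar\delta$. Let $z\in A$ be the class of $\zeta$. Every triple $(A,L_A,z)$ arises in this way. The group
\[
G=\C^n/\langle a_1,\dots,a_n,b_2,\dots,b_n\rangle
\]
is an extension of $A$ by $\C^*$. It is the complement of the zero section in the line bundle
\begin{equation}\label{Q}
Q=\varphi_{L_A}(\pm z)\in\Pic^0(A),
\end{equation}
where $\varphi_{L_A}$ is the isogeny defined by $L_A$; the sign will play no role. We have $X_t=G/\langle t\cdot g\rangle$, where $g\in G$ is the class of $(0,\zeta)$.

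Let $T$ be the toric surface containing the torus with coordinates $(w,t)$ and covered by the affine planes with coordinates
\[
x_j=wt^{-j},\qquad y_j=t^{j+1}w^{-1}\qquad(j\in\Z).
\]
Let $\C^*$ act on $w$, and let $\cY$ be the part of the associated bundle $G\times^{\C^*}T$ lying over a small disc $\Delta$ in the $t$-line. Call $p:\cY\to A$ the projection. The fibre of $\cY$ over $t=0$ is an infinite chain of $\PP^1$-bundles $P_j\to A$. Two consecutive ones meet along a common section $\Sigma_j=P_j\cap P_{j+1}$, which we identify with $A$ by means of $p$. Near $\Sigma_0$ there are local coordinates $(u,x,y)$, with $u\in A$, such that
\begin{equation}\label{local}
t=xy,\qquad P_0=\{y=0\},\qquad P_1=\{x=0\},
\end{equation}
and $\lambda\in\C^*$ acts by $(u,x,y)\mapsto(u,\lambda x,\lambda^{-1}y)$.

Translation by $t\cdot g$ extends to an automorphism $\rho$ of $\cY$. It sends $P_j$ to $P_{j+1}$, commutes with $\C^*$ and covers the translation by $z$ on $A$. The quotient
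\[
\cX=\cY/\langle\rho\rangle\longrightarrow\Delta
\]
is proper, with fibre $X_t$ over $t\ne0$. The central fibre $X_0$ is obtained from $P_0$ by glueing $\Sigma_{-1}$ to $\Sigma_0$. For principal polarizations this is the standard projective degeneration of torus rank one. In general $\cX$ is a finite \'etale cover of the family obtained by replacing $\operatorname{diag}(\delta)$ with the identity matrix, so it is also projective over $\Delta$.

Finally, let $\omega$ be the invariant K\"ahler form on $A$ representing $L_A$. Its pull-back to $\cY$ is $\rho$-invariant and descends to a closed form on $\cX$, still denoted $\omega$. Since $a_1$ is in the kernel of $\omega$, the terms of \eqref{dual} with $1\in J$ pair to zero with $\omega^k$. As $\delta_1=1$, the other terms project to the Poincar\'e dual of $\gamma_{c-1}(A)$. Hence, for $c\ge 2$ and $t\neq0$,
\begin{equation}\label{degree}
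\int_{X_t}\gamma_c(X_t)\cup\omega^k=\int_A\gamma_{c-1}(A)\cup\omega^k .
\end{equation}

\section{Limits of subvarieties of minimal class}\label{limits}

In this section $\delta_1=1$, $2\le c\le n-1$, and we assume $N_c(\delta)\ge0$. We consider the family of subsection \ref{degeneration}, with $(A,L_A)$ very general and $z$ of infinite order. Then the translates $F+jz$, $j\in\Z$, of a proper subvariety $F\subset A$ are pairwise distinct.

Consider the space of effective $k$-cycles contained in the fibres of $\cX\to\Delta$ (see \cite{barlet}). Since $\cX$ is projective over $\Delta$, this space has countably many irreducible components, each of them projective over $\Delta$. For all $t\ne0$ we have $\dim\cC_c(X_t)\ge N_c(\delta)+n$. So there is a component $\cW$ which maps onto $\Delta$, whose cycles over $t\ne0$ have class $\gamma_c$, and whose central fibre $\cW_0$ has pure dimension
\begin{equation}\label{dimW}
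\dim\cW_0=\dim\cW-1\ge N_c(\delta)+n .
\end{equation}
The group $\C^*$ is connected, so its action preserves $\cW$.

Each $Z\in\cW_0$ is the centre of a holomorphic arc $\sigma\mapsto Z_\sigma$ in $\cW$ with $t=\sigma^N$ for some $N\ge1$. The cycles $Z_\sigma$ are the fibres, counted with multiplicities, of an effective cycle $\cZ$ of dimension $k+1$, none of whose components lies over $\sigma=0$. We call $\cZ$ a \emph{total cycle} through $Z$.

A $k$-dimensional subvariety of $X_0$ will be called \emph{horizontal} if a lifting to $P_0$ has $k$-dimensional image in $A$. Otherwise it is \emph{vertical}, and its lifting is the full preimage in $P_0$ of a $(k-1)$-dimensional subvariety of $A$. A $k$-dimensional subvariety of the double locus of $X_0$ is horizontal.

\begin{lemma}\label{horizontal}
Every $Z\in\cW_0$ has exactly one horizontal component. It has multiplicity one, and $p$ maps a lifting of it birationally onto an element of $\cC_{c-1}(A)$.
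\end{lemma}
\begin{proof}
By continuity, $\int_Z\omega^k$ equals the number $\kappa>0$ in \eqref{degree}. Vertical components contribute $0$. Suppose that a horizontal component has multiplicity $m$ and has degree $m'$ over its image in $A$. This image has class $m''\gamma_{c-1}(A)$ for a positive integer $m''$, so the component contributes $mm'm''\kappa$. The lemma follows.
\end{proof}

We say that $Z\in\cW_0$ is \emph{good} if none of its components lies in the double locus. This is an open condition.

\begin{lemma}\label{good}
The variety $\cW_0$ contains a good cycle.
\end{lemma}
\begin{proof}
Take $Z\in\cW_0$ and suppose that its horizontal component $H$ lies in the double locus. Lift $H$ to $\Sigma_0$ and use the coordinates \eqref{local}. Let $\cZ$ be a total cycle through $Z$. At a general point of a divisor lying over $H$, the normalization of the support of $\cZ$ has local coordinates $(\eta,v)=(\eta,v_1,\dots,v_k)$ with $\sigma=\eta^r$. Since $xy=\eta^{rN}$, we have $x=\eta^a\varepsilon(\eta,v)$, where $\varepsilon$ is a unit.

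For $\eta\ne0$, apply the element $\eta^{-a}\in\C^*$ to $Z_{\eta^r}$. The resulting cycle belongs to $\cW$ and contains the points
\[
\bigl(u(\eta,v),\ \varepsilon(\eta,v),\ \eta^{rN}\varepsilon(\eta,v)^{-1}\bigr).
\]
By properness these cycles have a limit point $Z'\in\cW_0$ as $\eta\to0$. It contains the points $(u(0,v),\varepsilon(0,v),0)$. These are outside the double locus, and their image in $A$ has dimension $k$. Hence the unique horizontal component of $Z'$ is not contained in the double locus, and $Z'$ is good.
\end{proof}

Let now $Z$ be good. Its lifting to $P_0$ has the form
\[
Z^0=H+p^*V,
\]
where $H$ is horizontal and $V$ is an effective $(k-1)$-cycle on $A$. We put
\[
D=D(Z):=p(H)\in\cC_{c-1}(A),\qquad E^+:=H\cdot\Sigma_0,\qquad E^-:=H\cdot\Sigma_{-1}.
\]
We regard $E^\pm$ as effective $(k-1)$-cycles on $A$. They are supported on $D$.

Since $H\to D$ is birational, $H$ is the closure of the graph of a non-zero rational section $\psi$ of the pull-back of $Q$ to the normalization $\widehat D$ of $D$. Every component of $\dv(\psi)$ maps onto a component of $E^+$ or of $E^-$. If $D$ is normal, then $\dv(\psi)=E^+-E^-$.

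The next lemma is the analogue for cycles of the predeformability condition of \cite{li}.

\begin{lemma}\label{balancing}
The cycle $V+E^+$ is the translate by $z$ of the cycle $V+E^-$.
\end{lemma}
\begin{proof}
Lift to $\cY$ a total cycle $\cZ$ through $Z$, with $t=\sigma^N$, and use \eqref{local}. Near $\Sigma_0$ the fibre over $\sigma=0$ is $Z^0+\rho(Z^0)$, and none of its components lies in $\Sigma_0$. As $xy=\sigma^N$, we get
\[
\dv(y)\cdot\cZ=NZ^0,\qquad \dv(x)\cdot\cZ=N\rho(Z^0).
\]
The two iterated intersections of $\cZ$ with $\dv(x)$ and $\dv(y)$ are proper, so they agree as cycles (cf. \cite[Theorem 2.4, Case 1 of the proof]{fulton}). Therefore
\[
Z^0\cdot\Sigma_0=\rho(Z^0)\cdot\Sigma_0=\rho(Z^0\cdot\Sigma_{-1}).
\]
This is the assertion, because $\rho$ covers the translation by $z$.
\end{proof}

\begin{lemma}\label{chains}
Let $F$ be a component of $V+E^++E^-$. Then $F$ is an irreducible component of $(D+iz)\cap(D+jz)$ for some integers $i\ne j$. Moreover the multiplicities in $E^+-E^-$ of all the translates $F+iz$, $i\in\Z$, add up to $0$.
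\end{lemma}
\begin{proof}
Let $v_i,e_i^+,e_i^-\ge0$ be the multiplicities of $F+iz$ in $V,E^+,E^-$. These translates are distinct, so only finitely many of the numbers are non-zero. By Lemma \ref{balancing},
\begin{equation}\label{recursion}
v_i+e_i^+=v_{i-1}+e^-_{i-1}\qquad\text{for all } i .
\end{equation}
Summing over $i$ gives the second assertion.

Let $i_0$ and $i_1$ be the smallest and the largest index for which $v_i+e_i^++e_i^->0$. Equation \eqref{recursion} for $i=i_0$ gives $v_{i_0}=e^+_{i_0}=0$, so $e^-_{i_0}>0$. For $i=i_1+1$ it gives $v_{i_1}=e^-_{i_1}=0$, so $e^+_{i_1}>0$. In particular $i_0\ne i_1$, and
\[
F\subset(D-i_0z)\cap(D-i_1z).
\]
The two translates of $D$ are distinct, so their intersection has dimension at most $k-1=\dim F$.
\end{proof}

For $u\in A$ we consider the closed subset
\[
R(u):=\{D\in\cC_{c-1}(A)\mid \dim D\cap(D+u)\ge k-1\}.
\]
When $k=1$ the condition means that the intersection is not empty.

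\begin{prop}\label{step}
There is an integer $j\ne0$ such that
\[
N_c(\delta)+n\le 1+\dim R(jz).
\]
\end{prop}
\begin{proof}
By Lemma \ref{good} and \eqref{dimW}, there is an irreducible open subset $\cW'\subset\cW_0$ which consists of good cycles and has dimension at least $N_c(\delta)+n$. After shrinking $\cW'$, the liftings $Z^0$ form an algebraic family and $Z\mapsto D(Z)=p_*Z^0$ is a morphism
\[
\Phi:\cW'\longrightarrow\cC_{c-1}(A).
\]

We first look at the image of $\Phi$. By \eqref{Q} the line bundle $Q$ has infinite order, so its pull-back to $\widehat D$ is not trivial (subsection \ref{minimal}). Hence $\dv(\psi)\ne0$, and $E^++E^-\ne0$. By Lemma \ref{chains}, $D(Z)\in R(jz)$ for some $j\ne0$. Since $\cW'$ is irreducible and the sets $R(jz)$ are closed and countable in number, one value of $j$ works for all $Z\in\cW'$.

Now we look at the fibres. Fix $D$. The intersections of two distinct translates of $D$ by multiples of $z$ have countably many components altogether. By Lemma \ref{chains} there are only countably many possibilities for $V$ and for $\dv(\psi)$. The variety $\widehat D$ is normal and projective, so $\dv(\psi)$ determines $\psi$ up to a constant. Thus $\Phi^{-1}(D)$ is contained in a countable union of $\C^*$-orbits, and it has dimension at most $1$. We obtain $\dim\cW'\le1+\dim R(jz)$.
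\end{proof}

\section{Case $c=2$}

We start by constructing subvarieties of minimal class. They are quotients of base loci of pencils which are invariant under a Heisenberg group; for threefolds of type $(1,2,2)$ compare \cite{nr}.

\begin{lemma}\label{pencils}
If $n\ge3$, $\delta_1=1$ and $\delta_2=2$, then $N_2(\delta)\ge\chi_2(\delta)-1$.
\end{lemma}
\begin{proof}
Let $X$ be very general. Let $\pi:Y\to X$ be the isogeny defined by the sublattice generated by $2a_1,2b_1$ and the $a_i,b_i$ with $i\ge2$. Then $\pi^*c_1(L)=2c_1(M)$ for an ample line bundle $M$, whose alternating form takes the values
\[
2,\ 1,\ \delta_3/2,\ \dots,\ \delta_n/2
\]
on the pairs of this basis. So $h^0(M)=2\chi_2(\delta)$. Moreover $c_1(M)$ is indivisible and $Y$ has Picard number one, so every divisor in $|M|$ is reduced and irreducible.

The group $K=\ker\pi\cong(\Z/2)^2$ is generated by $a_1$ and $b_1$. It is contained in $\ker\varphi_M$, and the commutator pairing of $M$ takes the value $-1$ on $(a_1,b_1)$. The preimage of $K$ in the theta group of $M$ therefore has a unique irreducible representation $U$ of weight one, and $\dim U=2$. Hence
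\[
H^0(Y,M)=U\otimes W,\qquad\dim W=\chi_2(\delta).
\]
For each line $\ell\subset W$, the pencil $U\otimes\ell$ has a $K$-invariant base scheme $B_\ell$ of codimension $2$. It is the preimage of a subscheme $Z_\ell\subset X$, whose class is $c_1(L)^2/4=\gamma_2$. In particular $Z_\ell$ is generically reduced. So the complete intersection $B_\ell$ is reduced, and it is determined by the cycle of $Z_\ell$.

Let $\alpha\in\Pic^0(Y)$. Since $H^i(M^{-1}\otimes\alpha)=0$ for $i\le 1$, the Koszul complex gives
\[
H^0(\mathcal I_{B_\ell}\otimes M\otimes\alpha)\cong H^0(\alpha)^{\oplus2}.
\]
For trivial $\alpha$ this shows that $B_\ell$ determines $\ell$. For non-trivial $\alpha$ the space is zero, so $B_\ell+y=B_{\ell'}$ is possible only for $y$ in the finite group $\ker\varphi_M$. Thus the map $(\ell,x)\mapsto Z_\ell+x$ from $\PP(W)\times X$ to $\cC_2(X)$ has finite fibres.
\end{proof}

When $\chi_2=1$, the limits of section \ref{limits} give a parity condition.

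\begin{lemma}\label{parity}
Let $n\ge4$ and $\delta=(1,d,\dots,d)$. If $N_2(\delta)\ge0$, then $d$ is even.
\end{lemma}
\begin{proof}
We use the notation of section \ref{limits}. Here $L_A=d\Theta$ for a principal polarization $\Theta$. Since $A$ is very general, its theta divisor is smooth \cite{am}. By generic transversality of translates, we can choose $z$ so that $\Theta$ meets $\Theta+jz$ transversally for all $j\ne0$.

Take a good cycle $Z\in\cW_0$. Then $D=D(Z)$ is a translate of $\Theta$. For $j\ne0$, the intersection $F_j=D\cap(D+jz)$ is a smooth ample divisor on $D$. It is irreducible because $\dim D\ge2$. We have
\begin{equation}\label{Fj}
\OO_D(F_i-F_j)\cong\varphi_\Theta\bigl((j-i)z\bigr)|_D .
\end{equation}
The map $\Pic^0(A)\to\Pic(D)$ has finite kernel, so the $F_j$ are pairwise distinct.

Each component of $E^\pm$ lies in $D$ and, by Lemma \ref{chains}, in some $D+jz$ with $j\ne0$. So we can write
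\[
\dv(\psi)=E^+-E^-=\sum_{j\ne0}m_jF_j .
\]
If $i\ne0$ and $F_j+iz\subset D$, then $F_j=F_{-i}$, that is $i=-j$. Hence the only translates $F_j+iz$ contained in $D$ are $F_j$ and $F_j-jz=F_{-j}$. The second assertion of Lemma \ref{chains} now gives $m_{-j}=-m_j$. By \eqref{Fj},
\[
Q|_D\cong\OO_D\Bigl(\sum_{j>0}m_j(F_j-F_{-j})\Bigr)\cong\varphi_\Theta\Bigl(-2\sum_{j>0}jm_j\,z\Bigr)\Big|_D .
\]
On the other hand $Q=\varphi_\Theta(\pm dz)$ by \eqref{Q}. Since $z$ has infinite order, we conclude that $d=\pm2\sum_{j>0}jm_j$.
\end{proof}

\begin{teo}\label{teo2}
Let $n\ge3$ and $\delta_1=1$.
\begin{enumerate}
\item[a)] We have $N_2(\delta)\le\chi_2(\delta)-1$, with equality if $\delta_2$ is even.
\item[b)] If $n=3$ or $\delta_3$ is even, then $N_2(\delta)\ge0$.
\item[c)] If $\delta_2=\delta_n$, then $N_2(\delta)\ge0$ if and only if $n=3$ or $\delta_2$ is even.
\end{enumerate}
\end{teo}
\begin{proof}
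By Proposition \ref{step} and \eqref{divisors},
\[
N_2(\delta)+n\le1+\dim\cC_1(A)=\chi_1(\bar\delta)-1+n ,
\]
and $\chi_1(\bar\delta)=\chi_2(\delta)$. Suppose that $\delta_2$ is even and put $\delta'=(\delta_2/2,\delta_2,\delta_3,\dots,\delta_n)$. This is a multiple of a type as in Lemma \ref{pencils}, and $\chi_2(\delta')=\chi_2(\delta)$. Lemma \ref{isogeny} gives the opposite inequality, which proves a).

If $\delta_3$ is even, apply the same two lemmas with $\delta'=(\delta_3/2,\delta_3,\delta_3,\delta_4,\dots,\delta_n)$. If $n=3$, apply Lemma \ref{isogeny} with $\delta'=(\delta_3,\delta_3,\delta_3)$; a general principally polarized threefold is a Jacobian and contains its Abel--Jacobi curve. This proves b). Part c) follows from b) and Lemma \ref{parity}.
\end{proof}

\section{Case $c\ge3$}

Now $D$ has codimension at least two in $A$, and meeting a translate along a divisor is a strong condition. The following lemma uses the non-degeneracy of subvarieties in the sense of Ran \cite{ran}. Notice that the bound does not depend on the dimension of $D$.

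\begin{lemma}\label{translates}
Let $(A,L_A)$ be very general of dimension $m$, and let $D\subset A$ be a subvariety of dimension $k$, with $1\le k\le m-2$. Then the closed set
\[
\{u\in A\mid\dim D\cap(D+u)\ge k-1\}
\]
has dimension at most $2$.
\end{lemma}
\begin{proof}
If $k=1$ the set is $D-D$, and there is nothing to prove. Let $k\ge2$ and suppose that the set has a component $U$ of dimension at least $3$. The fibre over $u$ of the difference map $D\times D\to A$ is identified with $D\cap(D+u)$ by the first projection. For general $u\in U$ it has dimension exactly $k-1$, since $D$ has finite stabilizer. So there is a subvariety $\Gamma\subset D\times D$ which maps onto $U$ with general fibre of pure dimension $k-1$.

Fix a general $u\in U$ and a component of the fibre of $\Gamma$ over $u$, and identify this component with a subvariety $F\subset D$. For general $x\in F$, the variety $\Gamma$ is smooth at $(x,x-u)$ and $\Gamma\to U$ is a submersion there. Regard all tangent spaces to subvarieties of $A$ as subspaces of $T_0A$. Let $T_1$ and $T_2$ be the images of $T_{(x,x-u)}\Gamma$ under the two projections. Both have dimension at most $k$ and both contain $T_xF$, so $\dim(T_1+T_2)\le k+1$. Moreover $T_uU\subset T_1+T_2$. Hence
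\begin{equation}\label{tangent}
\dim(T_xF+T_uU)\le k+1\qquad\text{for general }x\in F .
\end{equation}

Choose a subspace $S\subset T_uU$ of dimension $3$. As $m-3\ge k-1$, there are $k-1$ linearly independent holomorphic $1$-forms on $A$ which vanish on $S$. Let $\theta\ne0$ be their exterior product. The class of $F$ is a positive multiple of $c_1(L_A)^{m-k+1}$, and
\[
\int_A\theta\wedge\bar\theta\wedge c_1(L_A)^{m-k+1}\ne0 .
\]
So $\theta$ does not vanish on $T_xF$ for general $x\in F$. This forces $T_xF\cap S=0$, and then $\dim(T_xF+S)=k+2$. This contradicts \eqref{tangent}.
\end{proof}

\begin{teo}\label{teo3}
For every type $\delta$ and every $c$ with $2\le c\le n-1$ we have
\[
N_c(\delta)\le\chi_c(\delta)-1-\frac{(c-2)(2n-c-3)}{2}.
\]
In particular, if $c\ge3$ and $\delta_c=\delta_n$, then $\gamma_c$ is not effective on a general abelian variety of type $\delta$.
\end{teo}
\begin{proof}
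We use induction on $c$, the case $c=2$ being Theorem \ref{teo2}. Let $c\ge3$. We may assume that $\delta_1=1$ and $N_c(\delta)\ge0$. Take $A$ very general of type $\bar\delta$ and put
\[
I=\{(D,u)\in\cC_{c-1}(A)\times A\mid D\in R(u)\}.
\]
The elements of $\cC_{c-1}(A)$ are subvarieties of codimension at least $2$. By Lemma \ref{translates},
\[
\dim I\le\dim\cC_{c-1}(A)+2=N_{c-1}(\bar\delta)+(n-1)+2 .
\]
So $\dim R(u)\le N_{c-1}(\bar\delta)+2$ for all $u$ in a dense open subset of $A$. Choose $z$ of infinite order such that all its non-zero multiples lie in this open subset. Proposition \ref{step} gives
\[
N_c(\delta)\le N_{c-1}(\bar\delta)-(n-3).
\]
We have $\chi_{c-1}(\bar\delta)=\chi_c(\delta)$ and
\[
\frac{(c-3)(2n-c-4)}{2}+(n-3)=\frac{(c-2)(2n-c-3)}{2},
\]
so the inequality follows from the induction hypothesis. If $c\ge3$ and $\delta_c=\delta_n$, then $\chi_c(\delta)=1$ and $n\ge4$, and the bound is negative.
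\end{proof}

Theorems \ref{teo2} and \ref{teo3} prove parts a), b) and c) of Theorem \ref{main}.

\section{Curves of minimal class and Prym varieties}

In this last section $c=n-1$ and $\delta_1=1$, so that $\chi_c(\delta)=e=\delta_n/\delta_{n-1}$.

Let $\widetilde C\to C$ be a double covering of a curve of genus $g$, branched at four points. Its Prym variety $P\subset J\widetilde C$ has dimension $g+1$, and the theta divisor restricts to a polarization $\Xi$ of type $(1,2,\dots,2)$. The composition of an Abel--Jacobi map with the projection $J\widetilde C\to P^\vee$ sends $[\widetilde C]$ to the class corresponding to $\Xi$ under
\[
H_2(P^\vee,\Z)\cong H^2(P,\Z).
\]
By \eqref{dual}, this is the minimal curve class for the dual polarization on $P^\vee$, which has type $(1,\dots,1,2)$. We use three known facts about Prym maps.
\begin{itemize}
\item[1)] For $g=2$ and four branch points, the Prym map is dominant and its general fibre is a curve, namely an open subset of an elliptic curve (Frediani, Naranjo and Spelta \cite{fns}).
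\item[2)] For $g=3$ and four branch points, the Prym map is dominant \cite{bcv,nr}.
\item[3)] A general principally polarized abelian variety of dimension $4$ or $5$ is the Prym variety of an \'etale double covering \cite{beauville}. It therefore contains a curve of twice the minimal class \cite[Chapter 12]{bl}.
\end{itemize}

\begin{teo}\label{teocurves}
Let $n\ge3$. Then
\[
N_{n-1}(\delta)\le e-1-\binom{n-2}{2}.
\]
Moreover, for a general $X$ of type $\delta$ the following hold.
\begin{enumerate}
\item[a)] If $n=3$, equality holds when $e\le2$ or $\delta_2$ is even.
\item[b)] If $n=4$ and $e$ is even, then $\gamma_3$ is effective. Equality holds when $e=2$.
\item[c)] If $n=4$ and $e=1$, or if $n=5$ and $e\le3$, then the smallest positive multiple of $\gamma_{n-1}$ which is effective is $2\gamma_{n-1}$.
\end{enumerate}
\end{teo}
\begin{proof}
The inequality is Theorem \ref{teo3} for $c=n-1$.

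In a), the cases where $e=1$ or $\delta_2$ is even are contained in Theorem \ref{teo2}. For $e=2$, take $P$ very general in 1). The curves $\widetilde C$ in the fibre over $P$ map birationally to curves of minimal class in $P^\vee$. They are not all isomorphic, since each of them has finitely many involutions. Hence $N_2(1,1,2)\ge1$, and we apply Lemma \ref{isogeny} with $\delta'=(\delta_2,\delta_2,2\delta_2)$.

By 2) we have $N_3(1,1,1,2)\ge0$. If $e$ is even, then $\delta_3$ divides $\delta_4/2$. So b) follows from Lemma \ref{isogeny} with $\delta'=(\delta_4/2,\delta_4/2,\delta_4/2,\delta_4)$.

In c) the upper bound is negative, so $\gamma_{n-1}$ is not effective. The class $2\gamma_{n-1}$ is effective by 3) and Lemma \ref{isogeny} with $\delta'=(\delta_n,\dots,\delta_n)$.
\end{proof}

\begin{cor}\label{corcurves}
Let $X$ be general of type $\delta$, with $\delta_1=1$.
\begin{enumerate}
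\item[a)] If $n=4$ and $\delta_4$ is a prime power, the minimal curve class is effective if and only if $\delta_4/\delta_3$ is even.
\item[b)] If $\delta_n$ is prime, the minimal curve class is effective if and only if $n\le3$ or $\delta=(1,1,1,2)$.
\end{enumerate}
\end{cor}
\begin{proof}
For $n\le3$ the class is effective, by \eqref{divisors} and Theorem \ref{teo2}. Let $n\ge4$. If $\delta_n$ is a power of $2$, both statements follow from Theorem \ref{teocurves}. Suppose that $\delta_n$ is odd. There is an isogeny $X\to X'$ such that $L$ is the pull-back of a principal polarization, and it sends $\gamma_{n-1}(X)$ to $\delta_n\gamma_{n-1}(X')$. For very general $X'$, an odd multiple of $\gamma_{n-1}(X')$ is not algebraic, by the theorem of \cite{egfs} quoted in the introduction. So $\gamma_{n-1}(X)$ is not effective.
\end{proof}

\end{document}
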